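\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ul}{u_{\rm lin}}
\newcommand{\dd}{{\rm d}}

\begin{document}

\title[Fourth-order NLS in dimension five]{Scattering theory in the critical
space for the five dimensional cubic fourth-order Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We carry the I-method down to the scaling-critical regularity for the
defocusing equation $iu_t+\Delta^2u+|u|^2u=0$ in five space dimensions.
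Combining it with a new interaction Morawetz estimate, we show that every datum
in $\dot H^{1/2}(\R^5)$ gives a global solution which scatters. No smallness,
symmetry, finite mass or a priori bound is assumed. The smoothing operator acts
in the time variable, and this keeps the modified energy under control for a
stretched exponential time.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the Cauchy problem for the defocusing cubic
fourth-order Schr\"odinger equation
\begin{equation}\label{eq}
\begin{cases}
iu_t+\Delta^2u+|u|^2u=0,\quad (t,x)\in\R\times\R^5,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
for a complex valued function $u$. Equations of this type go back to the work
of Karpman and Shagalov \cite{KS} on intense laser beams. The rescaling
\begin{equation}\label{scale}
u^\lambda(t,x)=\lambda^2u(\lambda^4t,\lambda x),\qquad\lambda>0,
\end{equation}
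maps solutions to solutions and preserves the $\dot H^{1/2}$ norm. Hence
\eqref{eq} is \emph{critical} in $\dot H^{1/2}(\R^5)$ and \emph{subcritical}
in $H^s(\R^5)$ for $s>\frac12$. Smooth solutions conserve
\[
M(u)=\int_{\R^5}|u|^2dx,\qquad
E(u)=\int_{\R^5}\Big(\tfrac12|\Delta u|^2+\tfrac14|u|^4\Big)dx,
\]
but neither quantity is finite for a general element of the critical space. In
this respect \eqref{eq} is the counterpart of the cubic nonlinear
Schr\"odinger equation (NLS) in $\R^3$. For defocusing equations that are
mass-supercritical and energy-subcritical, it is conjectured that all data in
the critical space give global solutions which scatter. See \cite{SZ} for a
recent statement in the case of the cubic NLS.

Pausader \cite{Pa07,Pa09} studied \eqref{eq} in the energy space $H^2$ and
obtained global well-posedness and scattering there. The theory below the
energy space started, for NLS, with Bourgain's Fourier truncation method
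\cite{Bo} and with the I-method of Colliander, Keel, Staffilani, Takaoka and
Tao \cite{CKSTT02}. In \cite{CKSTT04} the I-method was coupled with an
interaction Morawetz estimate, and this gave scattering. The same scheme was
applied in two dimensions by Colliander, Grillakis and Tzirakis \cite{CGT}, and
by Miao and Zheng \cite{MZ} for general and combined powers. Miao, Wu and Zhang
\cite{MWZ} adapted it to \eqref{eq} and reached $s>\frac{16}{11}$; see also
Dinh \cite{Di}.

For NLS with algebraic nonlinearity, the whole subcritical range was obtained
by Dodson \cite{Do19} for radial data. The radial assumption has recently been
removed by Su and Zhao \cite{SZ} in $\R^3$ and by Wang \cite{Wa} in $\R^2$.
These works exclude the critical exponent. At that exponent, the large data
results known to us need a further hypothesis. One may assume that the critical
norm stays bounded, as Kenig and Merle \cite{KM} did for NLS and Miao and Zheng
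\cite{MZ16} did for fourth-order equations in high dimensions. One may instead
restrict the data, as in Dodson's theorem \cite{Do21} on radial solutions of
the cubic wave equation.

Let us recall the mechanism of the I-method, in the form used in \cite{MZ}. One
smooths the solution above a frequency $N$ and rescales until the modified
energy $E(Iu)$ is small. The interaction Morawetz estimate splits the time axis
into polynomially many intervals. On each of them $E(Iu)$ changes by a negative
power of $N$, and the two powers are compared. Two things go wrong in
$\dot H^{1/2}$.

First, rescaling gains no power of $N$. The square summability of the dyadic
pieces of $u_0$ gains only a logarithm, along a sequence of scales. We
therefore need almost conservation for a time like $\exp(N^\beta)$ with
$\beta>3$. We achieve this by letting $I$ act \emph{in time}. A free wave of
frequency $N$ has time frequency $N^4$, and we show that the solution is the
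sum of a function which is Gevrey in time and a small radiation term.

Second, the mass is infinite. On $[0,T]$ the Morawetz estimate only bounds the
scale-invariant quantity
\[
\Lambda=T^{-1/4}\int_0^T\|u(t)\|_{L^4}^4\,dt
\]
in terms of a truncated mass and energy, and these might grow with $T$. We show
that the radiation emitted in the past can be removed from the energy. What is
left is controlled by $\Lambda$ itself, and we arrive at
$\Lambda\lesssim\Lambda^{0.97}$.

We can now state the result.

\begin{theorem}\label{main}
For every $u_0\in\dot H^{1/2}(\R^5)$, problem \eqref{eq} has a unique global
solution $u\in C(\R;\dot H^{1/2})\cap L^{16/3}_tL^4_x(\R\times\R^5)$. There
exist unique $u_\pm\in\dot H^{1/2}(\R^5)$ such that
\begin{equation}\label{scat}
\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta^2}u_\pm\|_{\dot H^{1/2}}=0.
\end{equation}
If $u_0\in H^s(\R^5)$ with $s\ge\frac12$, then $u\in C(\R;H^s)$ and
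\eqref{scat} holds in $H^s$.
\end{theorem}

\begin{remark}
Our bound for the $L^{16/3}_tL^4_x$ norm depends on the profile of $u_0$ and
not only on its norm. The proof does not apply to the cubic NLS in $\R^3$. It
uses that the $L^{4/3}\to L^4$ decay of frequency localized waves is integrable
in time, which is false in that case.
\end{remark}

\begin{remark}
Several ideas are borrowed. The two-particle form of the Morawetz identity is
from \cite{CKSTT04,CGT}, its frequency localization is from \cite{CKSTT08},
and the one-particle fourth-order identity is due to Levandosky and Strauss
\cite{LS}. The decomposition in Lemma \ref{dec} is modelled on the
Lyapunov--Perron construction of inertial manifolds \cite{FST}, and its use
recalls exponential averaging \cite{Ne}. A modified energy which keeps the full
potential term appears in \cite{KMV}. Lemma \ref{old} is a double Duhamel
argument as in \cite{CKSTT08,Tao}, and \eqref{rec} is a long-time Strichartz
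recursion in the sense of Dodson \cite{Do12}.
\end{remark}

Section 2 contains the notation, the linear estimates and the local theory. The
interaction Morawetz estimate is proved in Section 3 and the almost
conservation law in Section 4. Section 5 combines them to prove Theorem
\ref{main}.

\section{Preliminaries}

\subsection{Notations}
The symbol $X\lesssim Y$ means $X\le CY$ with an absolute constant, and a
subscript shows any further dependence. We write $\|\cdot\|_r$ for the norm of
$L^r(\R^5)$, $\la f,g\ra=\int f\bar g$ and $F(u)=|u|^2u$. For a time interval
$I$ we put
\[
Y^q(I)=L^q_tL^4_x(I\times\R^5),\qquad S(I)=Y^{16/3}(I),
\]
and we omit $I$ when $I=\R$. The scaling \eqref{scale} multiplies the $Y^q$
norm by $\lambda^{3/4-4/q}$. For $g$ vanishing at negative times, set
\[
\mathcal Gg(t)=i\int_0^te^{i(t-s)\Delta^2}g(s)\,ds,\qquad
\ul(t)=e^{it\Delta^2}u_0 .
\]
Thus $u=\ul+\mathcal GF(u)$ for $t\ge0$.

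Fix an even cutoff $\varphi$, nonincreasing on $[0,\infty)$, equal to $1$ on
$[-1,1]$ and supported in $[-2,2]$. Fix also $\psi$, supported in $[4,5]$ and
positive inside, with $\int\psi=1$. We take both of Gevrey order
$\frac{21}{20}$, that is, with $m$-th derivatives bounded by
$C^{m+1}(m!)^{21/20}$. For $\kappa,\Omega>0$, the cutoffs in space and in time
are
\[
P_{\le\kappa}=\varphi(|D_x|/\kappa),\qquad
\Pi_{\le\Omega}=\varphi(D_t/\Omega).
\]
Further, $P_{>\kappa}=1-P_{\le\kappa}$, $\Pi_{>\Omega}=1-\Pi_{\le\Omega}$ and
$P_\kappa=P_{\le\kappa}-P_{\le\kappa/2}$. We abbreviate $P_\kappa u$ to
$u_\kappa$, and similarly for the other spatial cutoffs. Sums over $\kappa$ are
dyadic. ``Frequency $\le N$'' refers to the Fourier support. Bernstein's
inequality is used without comment.

\subsection{Strichartz estimates}
Stationary phase (see \cite{BKS}) and interpolation give
\begin{equation}\label{disp}
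\begin{split}
\|e^{it\Delta^2}P_\kappa f\|_\infty
&\lesssim\kappa^{-5}(\kappa^{-4}+|t|)^{-5/2}\|f\|_1,\\
\|e^{it\Delta^2}P_\kappa f\|_4
&\lesssim\kappa^{-5/2}(\kappa^{-4}+|t|)^{-5/4}\|f\|_{4/3}.
\end{split}
\end{equation}
Summing in $\kappa$, we find
\begin{equation}\label{disp2}
\|e^{it\Delta^2}\|_{L^{4/3}\to L^4}\lesssim|t|^{-5/8},\qquad
\int_\R\|e^{it\Delta^2}P_{>\kappa}\|_{L^{4/3}\to L^4}\,dt\lesssim\kappa^{-3/2}.
\end{equation}
By the $TT^*$ argument and the Littlewood--Paley inequality,
\begin{equation}\label{str}
\begin{gathered}
\|e^{it\Delta^2}f_\kappa\|_{Y^q}\lesssim\kappa^{5/4-4/q}\|f_\kappa\|_2
\quad(2\le q\le\infty),\\
\|e^{it\Delta^2}f\|_S\lesssim\|f\|_{\dot H^{1/2}},\qquad
\|e^{it\Delta^2}f\|_{Y^{16/5}}\lesssim\|f\|_2.
\end{gathered}
\end{equation}
We shall often use that convolution with $|t|^{-5/8}$ maps $L^a(\R)$ into
$L^q(\R)$ when $\frac1a=\frac1q+\frac38$ and $2\le q<\infty$. In particular
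$\|\mathcal GF(u)\|_S\lesssim\|u\|_S^3$. For $s\ge0$, the fractional product
rule and the dual of \eqref{str} give
\[
\big\||\nabla|^s\mathcal GF(u)\big\|_{L^\infty_tL^2_x\cap Y^{16/5}}
\lesssim\|u\|_S^2\big\||\nabla|^su\big\|_{Y^{16/5}} .
\]
These two estimates yield the local theory by the usual contraction argument.

\begin{proposition}[Local theory]\label{loc}
For $u_0\in\dot H^{1/2}$ there is a unique maximal solution
$u\in C([0,T_+);\dot H^{1/2})$ with finite $S$ norm on compact intervals. On
such intervals it depends continuously in $S$ on $u_0$. If
$\|u\|_{S([0,T_+))}<\infty$, then $T_+=\infty$ and $u$ scatters forward in
$\dot H^{1/2}$. If moreover $u_0\in H^s$ with $s\ge\frac12$, then
$u\in C([0,\infty);H^s)$ and $u$ scatters forward in $H^s$.
\end{proposition}

By a \emph{smooth solution} we mean one with data in $\bigcap_mH^m$. The
equation is energy-subcritical, so smooth solutions are global, stay in every
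$H^m$ and conserve the energy \cite{Pa07}.

\subsection{Nonlinear estimate}
Write $F'(b)h=2|b|^2h+b^2\bar h$. The next lemma is used both in time and in
space.

\begin{lemma}\label{com}
Let $\Pi$ be $\Pi_{\le N}$ or $P_{\le N}$. Let $u=b+h$, where $b$ has frequency
$\le N/100$ in the corresponding variable. Then
\[
F(\Pi u)-\Pi F(u)=R_1+R_2,\qquad R_1=F'(b)\Pi h-\Pi\big(F'(b)h\big).
\]
The term $R_1$ has frequency $\ge N/5$. The term $R_2$ is a sum of cubic
products of $b$, $h$, $\Pi h$ and their conjugates, possibly composed with
$\Pi$, and each product has at least two factors $h$ or $\Pi h$.
\end{lemma}

\begin{proof}
Expand, using $\Pi b=b$ and $\Pi F(b)=F(b)$. Split $h$ into a piece of
frequency $\le N/2$ and a piece of frequency $\ge N/4$. The first piece cancels
in $R_1$. The second contributes only frequencies $\ge N/4-N/50$.
\end{proof}

\section{Interaction Morawetz estimate}

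On $\R^5_x\times\R^5_y$ let
\[
H=\Delta_x^2+\Delta_y^2,\qquad r=x-y,\qquad
\nabla_r=\tfrac12(\nabla_x-\nabla_y).
\]
To a real vector field $X(r)$ we attach the skew-adjoint operator
$\mathcal A_X=X\cdot\nabla_r+\frac12\dv X$.

\begin{lemma}\label{pos}
Let $\alpha=\frac78$ and $X=|r|^{-\alpha}r$. If $Z\in\bigcap_mH^m(\R^{10})$
vanishes for large $|r|$, then
\[
\re\la HZ,\mathcal A_XZ\ra\gtrsim\iint|r|^{-4-\alpha}|Z|^2\,dxdy .
\]
\end{lemma}

\begin{proof}
Take the Fourier transform in $\frac12(x+y)$, with dual variable $2\zeta$.
Since
\[
|\zeta+k|^4+|\zeta-k|^4=2|\zeta|^4+2|k|^4+4|\zeta|^2|k|^2+8(\zeta\cdot k)^2,
\]
the operator $H$ becomes
\[
2|\zeta|^4+2\Delta_r^2-4|\zeta|^2\nabla_r\cdot\Gamma\nabla_r,\qquad
\Gamma=\mathrm{Id}+2e\otimes e,\quad e=\zeta/|\zeta|.
\]
The constant term contributes nothing. The other two operators are real, so we
may test them on real $f\in C_c^\infty(\R^5)$. Put $\omega=r/|r|$, and note that
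\[
\partial_jX_k=|r|^{-\alpha}(\delta_{jk}-\alpha\omega_j\omega_k),\qquad
\partial_{jk}\dv X=\tfrac{231}{64}|r|^{-\alpha-2}
\big(\tfrac{23}8\omega_j\omega_k-\delta_{jk}\big).
\]
The derivatives of $X$ up to order five are locally integrable, which justifies
the integrations by parts below.

{\bf $\bullet$ The fourth-order term.} Since $X$ is a gradient,
\begin{align*}
\la\Delta^2f,\mathcal A_Xf\ra=\int\Big(&2\partial_jX_k\,f_{ij}f_{ik}
-(\partial_{jk}\dv X)f_jf_k\\
&-\tfrac12(\Delta\dv X)|\nabla f|^2+\tfrac14(\Delta^2\dv X)f^2\Big).
\end{align*}
The last coefficient is a positive multiple of $|r|^{-4-\alpha}$, because
\[
\Delta^2|r|^{-\alpha}=\alpha(3-\alpha)(2+\alpha)(1-\alpha)|r|^{-4-\alpha}.
\]
With $g=\nabla f$, the sum of the first three terms is at least
\[
2|r|^{-\alpha}|\nabla^{\rm ang}g|^2+\tfrac{231}{64}|r|^{-\alpha-2}
\big(\tfrac{33}{16}|g|^2-\tfrac{23}8(\omega\cdot g)^2\big).
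\]
Fix a sphere centred at the origin and let $\bar g$ be the mean of $g$ on it.
On this sphere we have the Poincar\'e inequality
$\int|\nabla^{\rm ang}g|^2\ge4|r|^{-2}\int|g-\bar g|^2$, and also
\[
\int(\omega\cdot g)^2\le\tfrac75\int|g-\bar g|^2+\tfrac72\int(\omega\cdot\bar g)^2
=\tfrac75\int|g-\bar g|^2+\tfrac7{10}\int|\bar g|^2 .
\]
Up to the factor $|r|^{-\alpha-2}$, the resulting coefficient of
$\int|g-\bar g|^2$ is $8-\frac{231}{64}\cdot\frac{157}{80}$, and that of
$\int|\bar g|^2$ is $\frac{231}{64}\cdot\frac1{20}$. Both are positive.

{\bf $\bullet$ The second-order term.} We show that
\[
\la-\nabla\cdot\Gamma\nabla f,\mathcal A_Xf\ra
=\int\Big(\Gamma_{jl}\partial_jX_k\,f_lf_k
-\tfrac14(\nabla\cdot\Gamma\nabla\dv X)f^2\Big)\ge0 .
\]
Add to the integrand the divergence
$\frac25\dv\big(|r|^{-\alpha-2}(r-(r\cdot e)e)f^2\big)$. Write
$e=c\omega+s\omega'$ with a unit vector $\omega'\perp\omega$, and put
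$g=(\omega\cdot\nabla f,\omega'\cdot\nabla f)$. After discarding the squares of
the other components of $\nabla f$, the integrand is $|r|^{-\alpha}$ times
\begin{equation}\label{form}
g\cdot Bg+\tfrac45s\,\frac f{|r|}\,(s,-c)\cdot g+\beta\frac{f^2}{|r|^2},
\end{equation}
where
\begin{gather*}
B=\begin{pmatrix}(1-\alpha)(1+2c^2)&(2-\alpha)cs\\
(2-\alpha)cs&1+2s^2\end{pmatrix},\\
\beta=\tfrac{231}{256}\big(\tfrac{23}4s^2-\tfrac{13}8\big)
+\tfrac25\big(4-\tfrac{23}8s^2\big)\ge4s^2 .
\end{gather*}
We have $\det B=3(1-\alpha)-\alpha^2c^2s^2\ge\frac{47}{256}$, so $B$ is positive
definite. Moreover
\[
(s,-c)\cdot B^{-1}(s,-c)=\frac{3s^2+3(1-\alpha)c^2}{\det B}\le\frac{768}{47}.
\]
As $\frac4{25}\cdot\frac{768}{47}<4$, the form \eqref{form} is nonnegative.
\end{proof}

\begin{remark}
The usual weight $|x-y|$ corresponds to $\alpha=1$, for which $B$ is
indefinite. This is why we take $\alpha<1$. We make no use of the interaction
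estimates stated in \cite{Pa09,MWZ}.
\end{remark}

\begin{proposition}[Interaction Morawetz estimate]\label{mor}
Let $N\ge2$ and $|I|\le1$. Let $v$ have frequency $\le2N$ and solve
$v_t=i\Delta^2v+iG$ on $I$, with $G\in C(I;L^2)$. Assume
\[
\|v(t)\|_2^2\le\mathcal M\le K,\qquad\|v(t)\|^2_{\dot H^{1/2}}\le K .
\]
Then there are a real vector field $\Phi$ and a real function $\Psi$, of
spatial frequency $\le N/100$, such that
\begin{equation}\label{PhiPsi}
|\Phi|\lesssim N^{3/8}\mathcal M,\qquad|\dv\Phi|+|\Psi|\lesssim N^{3/8}K,\qquad
\dv\Phi\ge-CN^{-21/8}\mathcal M,
\end{equation}
and, with $\mathcal B=\Phi\cdot\nabla+\frac12\dv\Phi-i\Psi$,
\begin{equation}\label{morest}
cN^{-1/8}\int_I\|v\|_4^4\,dt+\int_I\re\la G,\mathcal Bv\ra\,dt
\le CN^{3/8}\mathcal MK .
\end{equation}
\end{proposition}

\begin{proof}
Let $R=N^3$ and $\chi=\varphi(|r|/R)$. Let $\phi\ge0$ be an even Schwartz
function with integral one and frequency $\le1/100$, and put
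\[
\tilde X=N^5\phi(N\cdot)*(\chi^2X),\qquad
\Phi=\tilde X*|v|^2,\qquad\Psi=\sum_k\tilde X_k*\im(\bar v\partial_kv).
\]
The field $\chi^2X$ is $O(R^{1/8})$, its gradient is $O(R^{1/8}/|r|)$, and its
divergence is at least $-CR^{-7/8}$. By Hardy's inequality and interpolation,
multiplication by it has norm $O(R^{1/8})$ on $\dot H^{1/2}$. These facts and
$\int|x-y|^{-1}|v(y)|^2dy\lesssim K$ give \eqref{PhiPsi}.

Let $Z=v(x)v(y)$ and
\[
\mathcal I(t)=\la i\mathcal A_{\tilde X}Z,Z\ra=\int|v|^2\Psi\,dx,
\qquad\text{so that}\quad|\mathcal I|\lesssim N^{3/8}\mathcal MK .
\]
Since $\tilde X$ is odd, the two forcing terms in the equation for $Z$
contribute equally. Integrating in $y$, we get
\[
\tfrac12\mathcal I'(t)=\re\la HZ,\mathcal A_{\tilde X}Z\ra+\re\la G,\mathcal Bv\ra .
\]
Now $\mathcal A_{\chi^2X}=\chi\mathcal A_X\chi$, whence
\[
\la HZ,\mathcal A_{\chi^2X}Z\ra
=\la H\chi Z,\mathcal A_X\chi Z\ra+\la[\chi,H]Z,\mathcal A_X\chi Z\ra .
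\]
The commutator has order three, and its coefficients are $O(R^{-1})$ and
supported in $R\le|r|\le2R$. After one integration by parts, the last term is
bounded by
\[
CR^{-7/8}\|Z\|_{H^2}^2\lesssim R^{-7/8}\|v\|_2^2\|v\|_{H^2}^2
\lesssim N^{3/8}\mathcal MK .
\]
Lemma \ref{pos} applies to the first term. As $H$ commutes with translations in
$r$, we may average the resulting inequality over the translates of $\chi^2X$.
This gives
\[
\re\la HZ,\mathcal A_{\tilde X}Z\ra\ge
cN^{39/8}\iint_{|x-y|\le1/N}|v(x)|^2|v(y)|^2-CN^{3/8}\mathcal MK .
\]
Since $v$ has frequency $\le2N$, we have
$|v|^2\lesssim N^5\la N\cdot\ra^{-6}*|v|^2$. Hence the double integral is
$\gtrsim N^{-5}\|v\|_4^4$. Integration over $I$ proves \eqref{morest}.
\end{proof}

\section{Almost conservation law}

In this section $\delta>0$ is a small absolute constant, $\Omega$ is large
depending on $\delta$, and $\eta=\Omega^{-1/100}$. The role of the I-operator
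is played by the time convolution
\[
Qf=\theta*f,\qquad\theta(t)=\varphi(2t)\,\Omega\check\varphi(\Omega t),
\]
where $\Omega\check\varphi(\Omega t)$ is the kernel of $\Pi_{\le\Omega}$. The
kernel $\theta$ is real, even and supported in $[-1,1]$, and
$\Omega^{-1}\theta(\cdot/\Omega)$ is bounded in the Schwartz class. Because
$\varphi$ is Gevrey, the two kernels differ by $O(e^{-c\Omega^{9/10}})$ in
$W^{1,1}(\R)$. On a free wave, $Q$ acts as $\hat\theta(\Delta^2)$, where
$\hat\theta(\lambda)=\int\theta(t)e^{-i\lambda t}dt$.

Let $u$ be a smooth solution, and put
\[
\ell(t)=e^{it\Delta^2}u(0),\quad\ell_\pm=1_{\pm t>0}\,\ell,\quad
U=1_{t>0}\,u,\quad D=U-\ell_+=\mathcal GF(U).
\]
We assume that
\begin{gather}
\|u(0)\|_4\le\eta,\qquad\|P_{>1}\ell\|_{S(\R_+)}\le2\delta,\label{H1}\\
\|\ell_\kappa\|_{Y^q(\R_+)}\le\eta\kappa^{-4/q}
\big(\kappa^{-3/4}+\kappa^{-1/2}+\kappa^{5/4}\Omega^{-1/2}\big)
\label{H2}
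\end{gather}
for all dyadic $\kappa$ and all $2\le q\le\infty$.

\begin{proposition}[Almost conservation law]\label{acl}
Let $10\le T\le\exp(\Omega^{7/8})$. Assume \eqref{H1}, \eqref{H2} and
\begin{equation}\label{H3}
|\la\Delta QD(t),\Delta Q\ell(t)\ra|\le\tfrac14\|\Delta QD(t)\|_2^2+\eta
\qquad(0\le t\le2T).
\end{equation}
Then $u=z+w$ on $[0,T]$, and
\[
\|z\|_{Y^\infty([0,T])}+\|w\|_{S([0,T])}\lesssim\delta,\qquad
\sup_{0\le t\le T}\|\Delta P_{\le1}D(t)\|_2\lesssim1 .
\]
\end{proposition}

We prove this by induction on the integer $n$ in the statement
\begin{equation}\label{ind}
\int_{t-1}^t\|U(s)\|_4\,ds\le\delta\qquad\text{for all }t\le n .
\end{equation}
Define
\[
\dd_af=f-f(\cdot-a),\qquad
\|z\|_{\rm Gev}=\sum_{m\ge0}(m!)^{-10/9}\|\partial_t^mz\|_{Y^\infty}.
\]

\begin{lemma}[Decomposition]\label{dec}
Assume \eqref{H1}, \eqref{H2} and \eqref{ind}, with $n\ge0$. There are functions
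$z,w$ on $\R\times\R^5$, vanishing for $t<4$ and $t<0$ respectively, such that
$U=z+w$ for $t\le n+4$. They satisfy $\|z\|_{\rm Gev}+\|w\|_S\lesssim\delta$ and
\begin{equation}\label{wmod}
\|w\|_{Y^q}\lesssim\eta,\qquad
\|\dd_aw\|_{Y^q}\lesssim\eta\big(|a|+\Omega^{-1}\big)^{1/q}
\qquad(q=2,3,\ a\in\R).
\end{equation}
\end{lemma}

\begin{proof}
{\bf $\bullet$ The free wave.} We claim that, for $0<a\le5$,
\begin{equation}\label{lmod}
\|\dd_a\ell_+\|_{Y^q}\lesssim\eta(a+\Omega^{-1})^{1/q}\quad(q=2,3),\qquad
\|\dd_a\ell_+\|_S\lesssim\delta .
\end{equation}
We may suppose $a\ge\Omega^{-1}$, since $\dd_af$ is the difference of
$\dd_{a+1/\Omega}f$ and a translate of $\dd_{1/\Omega}f$. We have
\[
\|\dd_a\ell_+\|_{Y^q}\lesssim\|\ell\|_{Y^q([0,a])}
+\sum_\kappa\min(1,a\kappa^4)\|\ell_\kappa\|_{Y^q(\R_+)} .
\]
For $q=2,3$ we have $\frac54-\frac4q<0$, so \eqref{H2} bounds the sum by
$C\eta a^{1/q}$. The first term obeys the same bound. To see this, use
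$\|P_{\le1}\ell(t)\|_4\lesssim\|u(0)\|_4$ for $t\le5$, then \eqref{H2} with
exponent $\infty$ for $1<\kappa\le a^{-1/4}$, and \eqref{H2} with exponent $q$
for the remaining $\kappa$. For the $S$ norm, treat $P_{\le1}\ell$ in the same
way and $P_{>1}\ell$ by \eqref{H1}.

{\bf $\bullet$ The equation.} Let $\mathcal Sf=\psi*f$ (convolution in time) and
$\mathcal K=(1-\mathcal S)\mathcal G$. Then
\begin{equation}\label{vol}
U=\mathcal SU+(1-\mathcal S)\ell_++\mathcal KF(U).
\end{equation}
The operator $\mathcal K$ is a convolution in time with the kernel
\[
i\int\psi(a)\big(1_{t>0}e^{it\Delta^2}-1_{t>a}e^{i(t-a)\Delta^2}\big)da .
\]
Its $L^{4/3}\to L^4$ norm is $\lesssim\min(t^{-5/8},t^{-5/4})$. For $t\le10$
this follows from \eqref{disp2}. For $t\ge10$ it follows from \eqref{disp},
because the difference gains a factor $\kappa^4$ at frequencies $\kappa\le1$.
Hence
\begin{equation}\label{Kmap}
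\mathcal K:L^a_tL^{4/3}_x\to Y^q\quad\text{if}\quad a=q=\infty,\quad
\text{or}\quad2\le q<\infty,\ \ 0\le\tfrac1a-\tfrac1q\le\tfrac38 .
\end{equation}

{\bf $\bullet$ The function $z$.} By \eqref{ind},
$\|\mathcal S(1_{t\le n}U)\|_{\rm Gev}\lesssim\delta$. The Gevrey norm is
submultiplicative by Leibniz' rule, and $\mathcal K$ commutes with
$\partial_t$. So the equation
\[
z=\mathcal S(1_{t\le n}U)+\mathcal KF(z)
\]
has a solution with $\|z\|_{\rm Gev}\lesssim\delta$, by contraction. It vanishes
for $t<4$.

{\bf $\bullet$ The function $w$.} We solve
\[
w=(1-\mathcal S)\ell_++\mathcal K\big(F(z+w)-F(z)\big).
\]
Let $f_1,f_2$ have norm $O(\delta)$ in $Y^\infty+S$. By \eqref{Kmap},
\[
\|\mathcal K(f_1f_2g)\|_{Y^q}\lesssim\delta^2\|g\|_{Y^q}
\qquad(q=2,3,\tfrac{16}3).
\]
Since $1-\mathcal S=\int\psi(a)\dd_a\,da$, \eqref{lmod} and a contraction give a
solution with $\|w\|_S\lesssim\delta$ and $\|w\|_{Y^2\cap Y^3}\lesssim\eta$.
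For $0<a\le1$, applying $\dd_a$ to the equation gives
\[
\|\dd_aw\|_{Y^q}\lesssim\|\dd_a\ell_+\|_{Y^q}+\delta^2\|\dd_aw\|_{Y^q}
+\delta\|\dd_az\|_{Y^\infty}\|w\|_{Y^q}.
\]
As $\|\dd_az\|_{Y^\infty}\lesssim a\delta$, this proves \eqref{wmod}.

Finally, $\mathcal SU=\mathcal S(1_{t\le n}U)$ for $t\le n+4$, because $\psi$ is
supported in $[4,5]$. On that range $U$ and $z+w$ solve the same Volterra
equation, by \eqref{vol}. Uniqueness in $S_{\rm loc}$ shows that they agree.
\end{proof}

Our modified energy is
\[
\mathcal E(t)=\tfrac12\|\Delta QD\|_2^2+\re\la\Delta QD,\Delta Q\ell\ra
+\tfrac14\|QU\|_4^4 .
\]
It vanishes for $t\le-1$. For $t\ge1$ it equals $E(Qu)$ minus the constant
$\frac12\|\Delta Q\ell\|_2^2$.

\begin{lemma}[Energy increment]\label{inc}
In the setting of Lemma \ref{dec}, suppose $n\le2\exp(\Omega^{7/8})$. Then, for
$2\le t_1\le n+3$,
\[
\Big|\int\psi(t-t_1+5)\,\mathcal E(t)\,dt\Big|\lesssim\eta .
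\]
\end{lemma}

\begin{proof}
The function $Y=QD+Q\ell=QU+Q\ell_-$ solves $Y_t=i\Delta^2Y+iQF(U)$. Thus
$\frac d{dt}\frac12\|\Delta Y\|_2^2=-\re\la QF(U),Y_t\ra$. Let
\[
\chi(t)=\int_t^\infty\big(\psi(s-t_1+5)-\psi(s+7)\big)ds .
\]
This function is supported in $[-3,t_1]$ and equals $1$ on $[-2,t_1-1]$. The
integral in the lemma is $\int\chi\mathcal E'dt=II_1-II_2$, where
\begin{align*}
II_1&=\int\chi\,\re\la F(QU)-QF(U),\partial_tQU\ra\,dt,\\
II_2&=\int\chi\,\re\la QF(U),\partial_tQ\ell_-\ra\,dt .
\end{align*}

{\bf $\bullet$ The estimate of $II_1$.} Only times $t\le n+4$ enter, so we may
replace $U$ by $z+w$. Put $\Omega'=\Omega/256$. The operator
$\Pi_{>\Omega'}\partial_t^{-m}$ has norm at most $(C/\Omega)^m$ on every
$L^q_t$. Taking $m\sim c\,\Omega^{9/10}$, we get
\[
\|\Pi_{>\Omega'}z\|_{Y^\infty}+\|\Pi_{>\Omega'}\chi\|_{L^1\cap L^\infty}
\lesssim e^{-c\Omega^{9/10}} .
\]
We now replace $Q$ by $\Pi=\Pi_{\le\Omega}$, $\chi$ by
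$\chi_1=\Pi_{\le\Omega'}\chi$, and $z+w$ by $b+h$, where
\[
b=\Pi_{\le\Omega'}(z+w),\qquad h=\Pi_{>\Omega'}w .
\]
Since $z+w$ is bounded in $Y^\infty+S$, these changes cost
$O\big((n+1)\Omega e^{-c\Omega^{9/10}}\big)=O(\eta)$.

By \eqref{wmod},
\[
\|h\|_{Y^q}\lesssim\eta\,\Omega^{-1/q}\qquad(q=2,3).
\]
Again by \eqref{wmod} with $q=2$, and by Bernstein's inequality in time, each
dyadic piece of $w$ with time frequency between $1$ and $2\Omega$ is $O(\eta)$
in $Y^\infty$. So is $\Pi_{\le1}w$. Therefore
\[
\|b\|_{Y^\infty}+\|\Pi h\|_{Y^\infty}\lesssim\delta+\eta\log\Omega\lesssim1 .
\]
Apply Lemma \ref{com} in time. The term $R_1$ is orthogonal to $\chi_1b_t$,
whose time frequency is at most $\Omega/64$. Hence
\begin{align*}
|II_1|&\lesssim\eta+\|R_1\|_{L^2_tL^{4/3}_x}\|\partial_t\Pi h\|_{Y^2}
+\|R_2\|_{L^1_tL^{4/3}_x}\|\partial_t(b+\Pi h)\|_{Y^\infty}\\
&\lesssim\eta+\Omega\big(\|h\|_{Y^2}^2+\|h\|_{Y^3}^3\big)\lesssim\eta .
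\end{align*}

{\bf $\bullet$ The estimate of $II_2$.} The integrand is supported in $[-1,1]$,
where $\chi=1$. With $k=(\theta*\theta)'$, we have
\[
II_2=\int_0^2\re\la F(u(t)),m_t(\Delta^2)u(0)\ra\,dt,\qquad
m_t(\lambda)=\int_0^\infty k(t+s)e^{-is\lambda}ds .
\]
Integrating by parts $j$ times,
\[
|\lambda^j\partial_\lambda^jm_t(\lambda)|
\le\int_0^\infty\big|\partial_s^j\big(s^jk(t+s)\big)\big|\,ds
\lesssim_j\Omega\la\Omega t\ra^{-3}.
\]
By Mikhlin's theorem and \eqref{H1},
$\|m_t(\Delta^2)u(0)\|_4\lesssim\eta\,\Omega\la\Omega t\ra^{-3}$. On $[0,4]$ we
have $u=w$. So, for $\Omega^{-1}\le a\le2$,
\[
\int_0^a\|u\|_4^3\,dt\le\|\dd_aw\|_{Y^3}^3\lesssim a .
\]
It follows that $|II_2|\lesssim\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{acl}]
Statement \eqref{ind} is trivial for $n=0$. Lemma \ref{dec} then gives $u=w$ on
$[0,4]$, so \eqref{ind} holds for $n=4$. Suppose it holds for some $n$ with
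$4\le n\le T+5$. By \eqref{H3},
\[
\mathcal E\ge\tfrac14\|\Delta QD\|_2^2+\tfrac14\|QU\|_4^4-\eta .
\]
Since $\psi$ is bounded below on the middle half of its support, Lemma
\ref{inc} yields
\begin{equation}\label{avg}
\int_{t-1}^t\big(\|\Delta QD\|_2^2+\|QU\|_4^4\big)ds\lesssim\eta
\qquad(3\le t\le n+2).
\end{equation}
For the same $t$, Lemma \ref{dec} gives
$\|U-QU\|_{Y^2([t-1,t])}\lesssim\|w\|_{Y^2}+\Omega^{-1}\lesssim\eta$. Hence
$\int_{t-1}^t\|U\|_4\,ds\lesssim\eta^{1/4}$, and \eqref{ind} holds for $n+1$.
This proves the claims on $z$ and $w$.

Now let $0\le t\le T$. By \eqref{avg} there is $t'\in[t+2,t+3]$ with
$\|\Delta QD(t')\|_2\le1$. By Duhamel's formula,
\[
\big\|P_{\le1}\big(QD(t')-\hat\theta(\Delta^2)e^{i(t'-t)\Delta^2}D(t)\big)\big\|_2
\lesssim\int_t^{t+4}\|F(u)\|_{4/3}\,ds\lesssim1 .
\]
As $|\hat\theta|\ge\frac12$ on $[0,16]$, the bound for $D$ follows.
\end{proof}

\section{Proof of Theorem \ref{main}}

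Fix $A,\nu_0\ge1$. We call a smooth solution \emph{admissible} if
$\|u_0\|_{\dot H^{1/2}}\le A$ and
\begin{equation}\label{adm}
\big\|P_{>\nu T^{-1/4}}\ul\big\|_{S([T/4,\infty))}\le\delta
\qquad\text{for all }T>0,\ \nu\ge\nu_0 .
\end{equation}
This notion is invariant under \eqref{scale}. Put
\[
p(t)=\|u(t)\|_4^4,\qquad
\Lambda(T)=\sup_{0<t\le T}t^{-1/4}\int_0^tp(s)\,ds .
\]
Until the end of the proof of Proposition \ref{impr}, $u$ is admissible and
$\Lambda$ is a number with
\begin{equation}\label{boot}
\Lambda\ge\max\{\Lambda(4),\Lambda_0\},
\end{equation}
where $\Lambda_0=\Lambda_0(A,\nu_0)$ is large. The same hypotheses then hold for
$u^\lambda$ whenever $\lambda\le1$. We set
\[
L=c_0\Lambda^{-1/5},\qquad\mathcal M=\Lambda^{1/5},\qquad N=\Lambda^{0.48},
\]
with a small absolute constant $c_0$.

\subsection{Low frequencies}
Define
\[
\mu_0^2=L^{-1}\int\min\Big(\frac{|\xi|}L,\frac L{|\xi|}\Big)^{1/2}
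|\xi|\,|\hat u_0(\xi)|^2d\xi\lesssim_A\mathcal M .
\]

\begin{lemma}[Almost conservation of the mass]\label{mass}
On $[0,4]$ we have
\begin{equation}\label{mass1}
\|u_{>L}\|_{L^\infty_tL^2_x}+L^{-5/4}\|u_{\le L}\|_{Y^\infty}
+\|P_{\le L}F(u)\|_{L^1_tL^2_x}+\|\mathcal GF(u)\|_{L^\infty_tL^2_x}
\lesssim\mu_0 .
\end{equation}
Moreover, if $g$ has frequency $\le2L$, then
\begin{equation}\label{mass2}
\int_0^4\!\!\int\big(|F(u)|+|F(u_{\le N})|\big)|g|\,dxdt
\lesssim L^{-5/4}\mu_0\|g\|_{Y^\infty([0,4])} .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu<\infty$ be the sum of the first two terms in \eqref{mass1}. By
H\"older's inequality,
\begin{equation}\label{split}
\|F(u)-F(u_{\le L})\|_1\lesssim\mu\,p^{1/2},\qquad
\|F(u_{\le L})\|_{4/3}\lesssim L^{5/4}\mu\,p^{1/2}.
\end{equation}
The first bound also holds with $F(u_{\le N})$ in place of $F(u)$. Now
$L^{5/2}\int_0^4p^{1/2}\lesssim\varepsilon:=c_0^{5/2}$. Hence
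$\|P_{\le L}F(u)\|_{L^1_tL^2_x}\lesssim\varepsilon\mu$, and \eqref{mass2} holds
with $\varepsilon\mu$ in place of $\mu_0$. By Duhamel's formula and the Sobolev
embedding $\dot H^{5/4}\subset L^4$,
\[
L^{-5/4}\|u_{\le L}\|_4\lesssim\mu_0+\varepsilon\mu .
\]
Next let $g=(1-P_{>L}^2)u$, so that $\|g\|_4\lesssim L^{5/4}\mu$. Since
$\re\la iF(u),u\ra=0$, we have
$\frac d{dt}\|u_{>L}\|_2^2=-2\re\la iF(u),g\ra$. Therefore
\[
\|u_{>L}\|_2^2\le\mu_0^2+C\varepsilon\mu^2 .
\]
For small $c_0$ these bounds give $\mu\lesssim\mu_0$. Finally,
$\mathcal GF(u)=\mathcal GP_{\le L}F(u)+u_{>L}-P_{>L}\ul$.
\end{proof}

\subsection{High frequencies}
By the Hardy--Littlewood maximal inequality, there is $t_0\in[\frac14,\frac12]$
such that
\begin{equation}\label{good}
\int_{[t_0-\tau,t_0+\tau]\cap[0,4]}p\,dt\lesssim\Lambda\tau
\qquad\text{for all }\tau>0 .
\end{equation}
In particular $p(t_0)\lesssim\Lambda$. We split the free wave
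$\ell(t)=e^{i(t-t_0)\Delta^2}u(t_0)$ as $\ell^1+\ell^2$, where
\[
\ell^1=\ul+e^{i(t-t_0)\Delta^2}P_{\le1}\mathcal GF(u)(t_0),\qquad
\ell^2=e^{i(t-t_0)\Delta^2}P_{>1}\mathcal GF(u)(t_0).
\]
Thus $\ell^2$ is the radiation emitted before the time $t_0$. We have no useful
bound for its energy, but it is well dispersed.

\begin{lemma}[Radiation from the past]\label{old}
For dyadic $\kappa\ge1$ and $2\le q\le\infty$,
\begin{gather}
\|\ell^2_\kappa\|_{Y^q([t_0,\infty))}\lesssim_A\Lambda^{0.55}\kappa^{-1/2-4/q},
\label{old1}\\
\kappa^4\int_{t_0}^4\min\big(p^{3/4}\|\ell^2_\kappa\|_4,\
\mathcal M^{1/2}p^{1/2}\|\ell^2_\kappa\|_\infty\big)dt\lesssim_A\Lambda^{1.32}.
\label{old2}
\end{gather}
\end{lemma}

\begin{proof}
Let $t\ge t_0$ and $\tau=\kappa^{-4}+t-t_0$. We use \eqref{disp} and
\eqref{good}. For the $L^\infty$ norm we also use \eqref{split} and
$P_{>1}F(u_{\le L})=0$. This gives
\begin{equation}\label{pt}
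\|\ell^2_\kappa(t)\|_4\lesssim\kappa^{-5/2}\tau^{-1/4}\Lambda^{3/4},\qquad
\|\ell^2_\kappa(t)\|_\infty\lesssim_A
\kappa^{-5}\tau^{-3/2}\mathcal M^{1/2}\Lambda^{1/2}.
\end{equation}
Interpolate the second bound with $\|\ell^2\|_2\lesssim_A\mathcal M^{1/2}$, which
comes from \eqref{mass1}. We obtain
\[
\|\ell^2_\kappa(t)\|_4\lesssim_A\kappa^{-5/2}
\min\big(\tau^{-1/4}\Lambda^{3/4},\ \tau^{-3/4}\mathcal M^{1/2}\Lambda^{1/4}\big).
\]
The $L^2_t$ norm of the minimum is $O(\mathcal M^{1/4}\Lambda^{1/2})$, and its
supremum is $O(\kappa^2\mathcal M^{1/4}\Lambda^{1/2})$. As
$\mathcal M^{1/4}\Lambda^{1/2}=\Lambda^{0.55}$, this proves \eqref{old1}.

By \eqref{good} and \eqref{pt}, the part of \eqref{old2} on which $\tau$ has a
given dyadic size is
\[
\lesssim_A\min\big(\kappa^{3/2}\tau^{3/4}\Lambda^{3/2},\
\kappa^{-1}\tau^{-1/2}\mathcal M\Lambda\big).
\]
The sum over dyadic $\tau$ is $O(\mathcal M^{3/5}\Lambda^{6/5})=O(\Lambda^{1.32})$.
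\end{proof}

\begin{lemma}\label{step}
Let $\kappa_*\in\{\Lambda^{0.45},N\}$. There is
$\kappa_0\in[\kappa_*,\kappa_*\Lambda^{0.01}]$ such that $u=z+w$ on
$I=[t_0,1]$, with
\[
\|z\|_{Y^\infty(I)}\lesssim\delta\kappa_0^{3/4},\qquad
\|w\|_{S(I)}\lesssim\delta,\qquad
\sup_I\|\Delta P_{\le\kappa_0}(u-\ell)\|_2^2\lesssim\kappa_0^3 .
\]
\end{lemma}

\begin{proof}
The numbers $e_\nu=\nu^{-3}\|\min(|\nabla|,\nu)^2u_0\|_2^2$ satisfy
$\sum_{\nu\ \rm dyadic}e_\nu\lesssim A^2$. So there is a dyadic
$\nu\in[\kappa_*\Lambda^{0.005},\kappa_*\Lambda^{0.01}]$ with
$e_\nu\lesssim_A1/\log\Lambda$. Choose $\Omega\sim(\log\Lambda)^{6/5}$ with
$\Omega^{1/4}$ dyadic, and put $\kappa_0=\nu\Omega^{-1/4}$.

Move the origin of time to $t_0$ and rescale with $\lambda=1/\kappa_0$. We apply
Proposition \ref{acl} with $T=\kappa_0^4(1-t_0)$. This is allowed, since
$T\le\Lambda^2\le\exp(\Omega^{7/8})$. It remains to check
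\eqref{H1}--\eqref{H3}. Note that $\kappa_0\ge\Lambda^{0.45}\ge\nu_0$, and that
any negative power of $\Lambda$ is much smaller than $\eta$.

{\bf $\bullet$ The contribution of $\ell^1$.} By \eqref{mass1}, after rescaling,
\[
\|\min(|\nabla|,\Omega^{1/4})^2\ell^1\|_2^2
\lesssim_A\kappa_0^{-3}(\nu^3e_\nu+\mathcal M)
\lesssim_A\frac{\Omega^{3/4}}{\log\Lambda}\sim\Omega^{-1/12}.
\]
Together with \eqref{str}, this gives \eqref{H2} for $\ell^1$ with $\eta/2$ in
place of $\eta$. It also gives $\|\Delta Q\ell^1\|_2^2\le\eta/2$, whence
\[
|\la\Delta QD,\Delta Q\ell^1\ra|\le\tfrac14\|\Delta QD\|_2^2+\eta/2 .
\]

{\bf $\bullet$ The contribution of $\ell^2$.} Rescaling turns the right side of
\eqref{old1} into
\[
\Lambda^{0.55}\kappa_0^{-5/4}\kappa^{-1/2-4/q}
\le\Lambda^{-0.01}\kappa^{-1/2-4/q}.
\]
This completes \eqref{H2}. Combined with \eqref{adm} for $T=1$, it gives the
second part of \eqref{H1}. The first part follows from
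$\kappa_0^{-3/4}p(t_0)^{1/4}\lesssim\Lambda^{-0.08}$.

For \eqref{H3} we work in the original variables. There $Q$ has the kernel
$\theta_*(s)=\kappa_0^4\theta(\kappa_0^4s)$, which is adapted to the scale
$\nu^{-4}$. By Duhamel's formula,
\[
\la\Delta QD(t),\Delta Q\ell^2(t)\ra
=i\int\theta_*(s)\int_{t_0<t'<t-s}
\la F(u(t')),\Delta^2\hat\theta_*(\Delta^2)e^{is\Delta^2}\ell^2(t')\ra\,dt'ds .
\]
Localized to frequency $\kappa$, the multiplier in this formula has a kernel
with $L^1$ norm $\lesssim\kappa^4\la\kappa/\nu\ra^{-1}\la\nu^4s\ra^3$. We pair
$\ell^2_\kappa\in L^4$ with $F(u)\in L^{4/3}$, or else
$\ell^2_\kappa\in L^\infty$ with $F(u)-F(u_{\le L})\in L^1$. By \eqref{split}
and \eqref{old2}, the whole expression is
\[
\lesssim_A\Lambda^{1.32}\sum_{\kappa\ge1}\la\kappa/\nu\ra^{-1}
\lesssim\Lambda^{1.32}\log\Lambda .
\]
Rescaling multiplies it by $\kappa_0^{-3}\le\Lambda^{-1.35}$, which makes it
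smaller than $\eta/2$. Thus \eqref{H3} holds, and the lemma follows by undoing
the scaling.
\end{proof}

\begin{lemma}[Long-time Strichartz estimate]\label{lts}
For $\kappa\ge N/256$,
\[
\|u_{>\kappa}\|_{S([1/2,1])}\lesssim\delta,\qquad
\int_{1/2}^1\|u_{>\kappa}\|_4^2\|u\|_4^2\,dt\lesssim_A1 .
\]
\end{lemma}

\begin{proof}
Use Lemma \ref{step} with $\kappa_*=\Lambda^{0.45}$, so that
$\kappa_0\le\Lambda^{0.46}$. All norms are taken on $I=[t_0,1]$. We have
$P_{>\kappa}F(u_{\le\kappa/8})=0$ and
\[
\|F(u)-F(u_{\le\kappa/8})\|_{4/3}
\lesssim\|u_{>\kappa/8}\|_4\big(\|z\|_4^2+\|w\|_4^2\big).
\]
In Duhamel's formula from $t_0$, use the second bound of \eqref{disp2} for the
term with $z$ and the first bound for the term with $w$. For
$\kappa\ge\kappa_0$ and $q\in\{2,\frac{16}3\}$ this gives
\begin{equation}\label{rec}
\|u_{>\kappa}\|_{Y^q}\le\|\ell_{>\kappa}\|_{Y^q}+C\delta^2\|u_{>\kappa/8}\|_{Y^q}.
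\end{equation}
By \eqref{adm}, \eqref{str} and \eqref{old1}, for the same $\kappa$,
\[
\|\ell_{>\kappa}\|_S\lesssim\delta,\qquad
\|\ell_{>\kappa}\|_{Y^2}\lesssim_A\kappa^{-5/4}.
\]
Also $\|u\|_{Y^q}\lesssim\Lambda$. We require $\delta$ to satisfy
$C\delta^2\le8^{-1000}$. Starting from $\kappa\ge N/256$, we iterate \eqref{rec}
until the frequency falls below $\kappa_0$. This takes at least
$0.01\log_8\Lambda$ steps, so the last term acquires a factor of at most
$\Lambda^{-10}$. Hence $\|u_{>\kappa}\|_S\lesssim\delta$ and
$\|u_{>\kappa}\|_{Y^2}\lesssim_AN^{-5/4}$. The integral in the lemma is therefore
$\lesssim_A\kappa_0^{3/2}N^{-5/2}+\delta^4\lesssim1$.
\end{proof}

\subsection{The a priori bound}

\begin{proposition}\label{impr}
If $u$ is admissible and \eqref{boot} holds, then
\[
\int_{1/2}^1p(t)\,dt\lesssim_A\Lambda^{0.97}.
\]
\end{proposition}

\begin{proof}
We first bound the critical norm below the frequency $N$. For $t\le1$ and
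$k\ge0$, let $d_k(t)$ be the part of $\mathcal GF(u)(t)$ which comes from the
times in $[2^{-k-1},2^{-k}]$. Apply \eqref{mass1}, and Lemma \ref{step} with
$\kappa_*=N$, to $u^\lambda$ with $\lambda=2^{-k/4}$. Since
$\kappa_0^3\le\Lambda^{3/2}$, we get
\[
\|d_k\|_2^2\lesssim_A2^{-k/4}\mathcal M,\qquad
\|\Delta P_{\le N}d_k\|_2^2\lesssim2^{3k/4}\Lambda^{3/2}.
\]
Consequently
\[
\|P_{\le N}d_k\|_{\dot H^{1/2}}^2
\lesssim_A\min\big(\mathcal M^{3/4}\Lambda^{3/8},\ 2^{-k/4}N\mathcal M\big).
\]
We sum the square roots over $k$, which costs a factor $\log\Lambda$, and add
$\ul$. As $\mathcal M^{3/4}\Lambda^{3/8}=\Lambda^{0.525}$, the function
$v=u_{\le N}-u_{\le L}$ satisfies on $[0,1]$
\[
\|v\|_2^2\lesssim_A\mathcal M,\qquad
\|v\|_{\dot H^{1/2}}^2\le K:=\Lambda^{0.53}.
\]

Now apply Proposition \ref{mor} to $v$ on $[\frac12,1]$. The forcing term is
\[
G=F(u_{\le N})-P_{\le L}F(u)+\big(P_{\le N}F(u)-F(u_{\le N})\big)=:G_1+G_2+G_3 .
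\]
We show that each $II_j=\int_{1/2}^1\re\la G_j,\mathcal Bv\ra\,dt$ is at least
$-C_AN^{3/8}\mathcal MK$.

{\bf $\bullet$ The estimate of $II_1$.} Integration by parts gives
\[
\re\la G_1,\mathcal Bv\ra=\tfrac14\int(\dv\Phi)|u_{\le N}|^4dx
-\re\la F(u_{\le N}),\mathcal Bu_{\le L}\ra .
\]
By \eqref{PhiPsi}, the time integral of the first term is at least
$-C_AN^{-21/8}\mathcal M\Lambda$. This is acceptable, since $\Lambda\le N^3K$.
For the second term we use \eqref{mass2} with $g=\nabla u_{\le L}$ and with
$g=u_{\le L}$. It contributes at most $C_AN^{3/8}(L\mathcal M+K)\mathcal M$ in
absolute value, and $L\mathcal M\le1$.

{\bf $\bullet$ The estimate of $II_2$.} The operator $\mathcal B$ is
skew-adjoint. By \eqref{PhiPsi} and \eqref{mass1},
\[
|II_2|\le\|\mathcal BP_{\le L}F(u)\|_{L^1_tL^2_x}\|v\|_{L^\infty_tL^2_x}
\lesssim_AN^{3/8}(L\mathcal M+K)\mathcal M .
\]

{\bf $\bullet$ The estimate of $II_3$.} Apply Lemma \ref{com} in space, with
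$b=u_{\le N/256}$ and $h=u_{>N/256}$. We have $v=(b-u_{\le L})+P_{\le N}h$. The
function $\mathcal B(b-u_{\le L})$ has frequency $\le N/50$, so it is orthogonal
to $R_1$. On functions of frequency $\le2N$, the operator $\mathcal B$ has
$L^4$ norm $\lesssim_AN^{3/8}(N\mathcal M+K)$. Hence, by Lemma \ref{lts},
\[
|II_3|\lesssim_AN^{3/8}(N\mathcal M+K)\int_{1/2}^1\|h\|_4^2\|u\|_4^2\,dt
\lesssim_AN^{3/8}\mathcal MK,
\]
where we used $N\le K$.

Inserting these bounds in \eqref{morest}, we obtain
\[
\int_{1/2}^1\|v\|_4^4\,dt\lesssim_AN^{1/2}\mathcal MK
=\Lambda^{0.24+0.2+0.53}=\Lambda^{0.97}.
\]
The pieces $u_{\le L}$ and $u_{>N}$ contribute $O_A(1)$, by Lemmas \ref{mass}
and \ref{lts}.
\end{proof}

\begin{proposition}\label{apr}
If $\Lambda_0(A,\nu_0)$ is large enough, then every admissible solution
satisfies $\Lambda(T)\le\Lambda_0$ for all $T>0$.
\end{proposition}

\begin{proof}
Put $\Lambda=\max\{\Lambda(4T),\Lambda_0\}$. By Proposition \ref{impr} and
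scaling, $\int_{t/2}^tp\lesssim_At^{1/4}\Lambda^{0.97}$ for all $t\le T$.
Summing over dyadic intervals, we get
\[
\Lambda(T)\le\max\{\Lambda(4T),\Lambda_0\}^{0.98}.
\]
If $\Lambda(T)>\Lambda_0$ for some $T$, then $\Lambda(4^kT)$ grows doubly
exponentially in $k$. This is impossible, because conservation of energy gives
$\Lambda(4^kT)\le4E(u_0)(4^kT)^{3/4}$.
\end{proof}

\subsection{Global well-posedness and scattering}
Let $u$ be admissible and put $s_k=\|u\|_{S([2^{k-1},2^k])}$ for
$k\in\mathbb Z$. By Proposition \ref{apr}, Lemmas \ref{mass} and \ref{lts} apply
with $\Lambda=\Lambda_0$ to every $u^\lambda$. Take $\lambda=2^{k/4}$, and let
$\mu_k$ be the corresponding value of $\mu_0$. By \eqref{mass1},
$\|P_{\le N}u^\lambda\|_4\lesssim N^{5/4}\mu_k$. Hence
\[
s_k\lesssim\delta+N^{5/4}\mu_k,\qquad\sum_k\mu_k^2\lesssim A^2/L,
\]
where the second bound follows from the definition of $\mu_0$. In particular,
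\[
s_k^3\lesssim\delta^2s_k+N^{15/4}\mu_k^3 .
\]

On the other hand, Duhamel's formula and \eqref{disp2} give
\[
s_k\lesssim\|\ul\|_{S([2^{k-1},2^k])}+\sum_{j\le k}2^{-7(k-j)/16}s_j^3 .
\]
Here the terms $j\in\{k-1,k\}$ are estimated by fractional integration, and the
others by H\"older's inequality. Take the $\ell^{16/3}$ norm over $k\le k_1$,
which is finite for a smooth solution. The term with $\delta^2$ can be absorbed.
Letting $k_1\to\infty$, we conclude that
\begin{equation}\label{final}
\|u\|_{S([0,\infty))}\le C(A,\nu_0)
\end{equation}
for every admissible solution.

Finally, let $u_0\in\dot H^{1/2}(\R^5)$ be arbitrary. Choose $T_1$ and
$\kappa_1\ge1$ such that
\[
\|\ul\|_{S([T_1/4,\infty))}+\|P_{>\kappa_1}u_0\|_{\dot H^{1/2}}\le c\delta,
\qquad T_1\ge1,
\]
with $c$ small. Then \eqref{adm} holds with $\delta/2$ in place of $\delta$ and
with $\nu_0=\kappa_1T_1^{1/4}$. Indeed, the first term handles $T\ge T_1$ and the
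second handles $T\le T_1$. Thus all smooth data close enough to $u_0$ in
$\dot H^{1/2}$ give admissible solutions, with this $\nu_0$ and with
$A=\|u_0\|_{\dot H^{1/2}}+1$.

By \eqref{final} and the continuous dependence in Proposition \ref{loc}, the
maximal solution with data $u_0$ satisfies
$\|u\|_{S([0,T_+))}\le C(A,\nu_0)$. Proposition \ref{loc} now gives global
existence and scattering for positive times, in $\dot H^{1/2}$ and also in $H^s$
when $u_0\in H^s$. Negative times follow by considering $\bar u(-t)$, and
$u_\pm$ are unique because $e^{it\Delta^2}$ is unitary. This proves Theorem
\ref{main}.\qed

\end{document}
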